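\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dimtot}{\operatorname{dimtot}}

\begin{document}

\title{Frobenius twists and the characteristic cycle\\
of a proper direct image}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Saito's conjecture that characteristic cycles of constructible
complexes commute with proper push-forward. The equality holds with integer
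coefficients, for every morphism of smooth schemes over a perfect field
that is proper on the support, and also for locally separated algebraic
spaces. The main step shows that the direct image of the singular support
acquires the expected dimension after finitely many relative Frobenius
twists. This also gives a formula for the characteristic cycle of a proper
direct image as a cycle, and not only up to rational equivalence.
\end{abstract}

Fix a perfect field $k$ and a finite field $\Lambda$ whose characteristic is
invertible in $k$. To a constructible complex $\F$ of $\Lambda$-modules on a
smooth scheme $X$ over $k$, Beilinson \cite{Be} attaches the singular support
$SS\F\subset T^*X$, and Saito \cite{S1} attaches a cycle $CC\F$ on it.
This article determines the behaviour of $CC\F$ under proper direct images.

Let $f\colon X\to Y$ be a morphism of equidimensional smooth schemes of
finite type over $k$ which is proper on the support of $\F$, and put
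$m=\dim Y$. Theorem \ref{thmmain} asserts that
\begin{equation*}
CCRf_*\F=f_!CC\F\qquad\text{in }\CH_m(f_\circ SS\F).
\tag{\ref{eqmain}}
\end{equation*}
The notation is recalled in Subsection \ref{sscyc}. This is the whole of
Saito's conjecture \cite[Conjecture 1]{S2}, \cite[Conjecture 2.2.1]{S3}.
No prime is inverted, nothing is assumed quasi-projective, and there is no
condition on $\dim f_\circ SS\F$. The proof applies equally to locally
separated algebraic spaces.

If $\dim f_\circ SS\F>m$, the formula determines only a rational equivalence
class. We also determine the cycle. Let $k$ have characteristic $p>0$. Using
the graph, we may suppose $f$ smooth. Let $f^{(e)}\colon X^{(e)}\to Y$ be the
base change of $f$ by the $e$-th power of the Frobenius of $Y$, and let
$\F^{(e)}$ be the pull-back of $\F$. We prove in Theorem \ref{thmdim} that
\begin{equation*}
\dim f^{(e)}_\circ SS\F^{(e)}\leqq m
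\tag{\ref{eqdim}}
\end{equation*}
for all large $e$. For such $e$ we obtain an equality of cycles
\begin{equation*}
CCRf_*\F=f^{(e)}_!CC\F^{(e)}.
\tag{\ref{eqcycle}}
\end{equation*}

Saito proved (\ref{eqmain}) in \cite[Theorem 2.2.5]{S3} when $Y$ is
projective, $f$ is quasi-projective and $\dim f_\circ SS\F\leqq m$.
Umezaki, Yang and Zhao \cite{UYZ} proved the resulting equality in
$\CH_0(Y)$ for projective varieties over a finite field. The strongest
earlier result known to us is due to Abe \cite{Ab}, who proved
(\ref{eqmain}) for separated schemes in $\CH_m(f_\circ SS\F)[1/p]$.
The microlocal construction of Saito, Xiong and Yang \cite{SXY} gives the
image of (\ref{eqmain}) in \'etale cohomology with supports. Neither of the
last two results sees $p$-torsion. Our proof uses Saito's theorem, and does
not use the theorems of \cite{Ab} or \cite{SXY}.

Chow's lemma does not by itself reduce (\ref{eqmain}) to projective
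morphisms. It introduces auxiliary complexes with uncontrolled singular
supports, and so gives an equality only in the Chow group of a larger set.
The inequality (\ref{eqdim}) removes this difficulty. After twisting, the
larger set has dimension at most $m$ and carries no rational equivalence
between $m$-cycles. We prove (\ref{eqdim}) in Subsection \ref{ssdim} by
applying the generic transversality theorem of \cite{S3} to a partial Radon
transform. The use of the Radon transform and of a Veronese embedding to
bound a dimension goes back to Beilinson \cite{Be}.

For this to be useful, twisting must preserve the class $f_!CC\F$. So we need
(\ref{eqmain}) for a relative Frobenius. In Subsection \ref{ssFr} we deform a
Frobenius to a generically \'etale morphism $x\mapsto x^p+s\alpha x$. This
reduces the question to the compatibility of characteristic cycles with
restriction to a fibre that is transversal but not properly transversal.

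That compatibility is proved in Section \ref{sfam}. As a by-product we get
the pull-back formula for every transversal morphism, Theorem \ref{thmpb}.
The idea of tensoring with an Artin--Schreier sheaf and modifying the
parameter space by Orgogozo's theorem is taken from Abe \cite{Ab}, who
follows Laumon \cite{La}. Here we arrange it so that the rational
equivalence is given by non-conical cycles on the cotangent bundle with
integer coefficients. Their construction follows Saito's construction of
$CC\F$ and Deligne's proof of its integrality, both in \cite[Section 5]{S1}.
For relative curves, a closely related role is played by Kato's Swan
conductor with differential values \cite{Ka}, \cite{Hu}.

\tableofcontents

\section{Characteristic cycles in families}\label{sfam}

\subsection{Push-forward and pull-back of cycles}\label{sscyc}

A {\em smooth space} is an equidimensional, smooth and locally separated
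algebraic space of finite type over $k$. Every equidimensional smooth scheme
of finite type, separated or not, is a smooth space. A reader interested
only in schemes may read ``scheme'' throughout. We use the intersection
theory of \cite[Chapters 1--6]{Fu}, which is valid for algebraic spaces
\cite[6.1]{EG}, \cite{Kr}.

Let $X$ be a smooth space and let $C\subset T^*X$ be a closed conical subset
of any dimension. Its image in $X$ is called its base. For $f\colon X\to Y$,
consider
\[
T^*X\longleftarrow X\times_YT^*Y\longrightarrow T^*Y,
\]
and let $f_\circ C$ be the image in $T^*Y$ of the inverse image of $C$. We say
that $f$ is $C$-transversal if $f_\circ C$ lies in the zero section. If $f$ is
proper on the base of $C$, then $f_\circ C$ is closed. In this case the Gysin
map of the left arrow, followed by push-forward, defines
\[
f_!\colon\CH_{\dim X}(C)\to\CH_{\dim Y}(f_\circ C).
\]
A morphism $h\colon W\to X$ is $C$-transversal if
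$dh\colon W\times_XT^*X\to T^*W$ kills no non-zero element of $W\times_XC$.
Then $dh$ is finite on $W\times_XC$, and its image is denoted $h^\circ C$.
We define
\[
h^!\colon\CH_{\dim X}(C)\to\CH_{\dim W}(h^\circ C)
\]
as $(-1)^{\dim X-\dim W}$ times the Gysin map of $h$ followed by $dh_*$.
A pair $X\xleftarrow{h}W\xrightarrow{g}Y$ is $C$-transversal if $h$ is
$C$-transversal and $g$ is $h^\circ C$-transversal. Transversality is an
open condition on the source.

\begin{lm}\label{lmform}
{\rm 1.} The maps $f_!$ and $h^!$ are compatible with composition and with
enlarging $C$.

{\rm 2.} Let $f\colon X\to Y$ and $h\colon Y'\to Y$ be morphisms of smooth
spaces whose tangent maps together span $TY$ at every point of
$X'=X\times_YY'$. Let $f'\colon X'\to Y'$ and $h'\colon X'\to X$ be the
projections. Assume that $f$ is proper on the base of $C$ and that $h$ is
$f_\circ C$-transversal. Then $h'$ is $C$-transversal,
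$h^\circ f_\circ C=f'_\circ h'^\circ C$ and $h^!f_!=f'_!h'^!$.

{\rm 3.} If $q\colon E\to X$ is a vector bundle and $a\colon X\to E$ is a
section, then $q^!$ and $a_!$ are bijective.

{\rm 4.} Let $X\to\bA^1$ be smooth and $C$-transversal, and let
$i\colon X_0\to X$ be the fibre at $0$. Then $i^!$ kills every class that
vanishes on the complement of $X_0$.
\end{lm}

\begin{proof}
Assertion 1 follows from \cite[Theorems 6.2 and 6.5]{Fu}; see
\cite[Lemma 2.1.1]{S3}. In 2, we have an exact sequence
\[
0\to X'\times_YT^*Y\to (X'\times_XT^*X)\oplus(X'\times_{Y'}T^*Y')
\to T^*X'\to0.
\]
It gives the assertions on subsets. By the same theorems, it also shows that
both composites equal the Gysin map of $X'\times_YT^*Y\to T^*X$ followed by
push-forward to $T^*Y'$, with the same sign. In 3, both $q^\circ C$ and
$a_\circ C$ are vector bundles over $C$, and the maps are flat pull-backs up
to sign. In 4, the class comes from the fibre at $0$, whose normal bundle is
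trivial.
\end{proof}

Singular supports and characteristic cycles are \'etale local, so they are
defined on smooth spaces. We use the following properties. Here and below,
ULA means universally locally acyclic.

\begin{itemize}
\item[(a)] The set $SS\F$ has pure dimension $\dim X$, and its base is the
support of $\F$. If $h$ is $SS\F$-transversal, then
$SSh^*\F\subset h^\circ SS\F$. If a pair $(h,g)$ is $SS\F$-transversal, then
$g$ is ULA relatively to $h^*\F$
(\cite{Be}, \cite[Lemma 4.2.4]{S1}, \cite[Lemma 1.4.4]{S3}).

\item[(b)] The cycle $CC\F$ has integer coefficients and is additive in $\F$.
Over an algebraically closed field, it is characterized by the Milnor formula
$-\dimtot\phi_x(\F,g)=(CC\F,dg)_x$. Here $g$ is a function on an \'etale
chart, and $x$ is an isolated point of $(dg)^{-1}SS\F$ or lies outside it
\cite[Theorems 5.9 and 5.18]{S1}.

\item[(c)] If $f$ is proper on the support, then
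$SSRf_*\F\subset f_\circ SS\F$ \cite[Lemma 2.2]{Be}. The proof uses only
proper base change and applies to algebraic spaces. If moreover $f$ is an
immersion, then $SSRf_*\F=f_\circ SS\F$ and $CCRf_*\F=f_!CC\F$
\cite[Lemma 5.13]{S1}.

\item[(d)] Suppose that $h\colon W\to X$ is {\em properly} $SS\F$-transversal,
that is, transversal with $\dim W\times_XSS\F\leqq\dim W$. This holds if $h$
is smooth. Then $SSh^*\F=h^\circ SS\F$ and $CCh^*\F=h^!CC\F$
(\cite[Theorem 7.6]{S1}, \cite[Lemma 1.4.1]{S3}).
\end{itemize}

Both $SS\F$ and $CC\F$ are unchanged by extension of $\Lambda$ and commute
with extension of the perfect base field. For $SS\F$ see
\cite[Theorem 1.4]{Be}; for $CC\F$ it follows from (b).

If $f$ is proper on the support of $\F$, we put
\[
\delta(f,\F)=CCRf_*\F-f_!CC\F\in\CH_{\dim Y}(f_\circ SS\F).
\]
We use the same symbol for its image in the Chow group of a larger closed
subset. If $\dim f_\circ SS\F\leqq\dim Y$, it is a cycle, and its vanishing
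is \'etale local on $Y$. It vanishes if $f$ is an immersion or is finite
\'etale. By Lemma \ref{lmform} and (d), it commutes with smooth base change
on $Y$. If $g\colon Y\to Z$ is proper on the image of the support, then
\begin{equation}
\delta(gf,\F)=\delta(g,Rf_*\F)+g_!\delta(f,\F).
\label{eqcomp}
\end{equation}

\begin{lm}\label{lmimm}
Let $f\colon X\to Y$ be a smooth morphism of smooth spaces. Assume that $\F$
is supported on a closed subspace $W\subset X$ such that $W\to Y$ is a closed
immersion. Then $\delta(f,\F)=0$.
\end{lm}

\begin{proof}
Since $f$ is smooth, \'etale locally on $Y$ the morphism $f(W)\cong W\to X$
extends to a section $\sigma\colon Y\to X$. This is an immersion, and
$\F=R\sigma_*\G$ for $\G=Rf_*\F$. By (c), the set $f_\circ SS\F=SS\G$ has
dimension at most $\dim Y$, so the question is local. Now apply
(\ref{eqcomp}) to $f\sigma=1$.
\end{proof}

\subsection{Nearby cycles over valuation rings}\label{ssval}

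From here to the end of Subsection \ref{ssdim}, the field $k$ has
characteristic $p>0$. After enlarging $\Lambda$, we fix a non-trivial
character $\mathbf F_p\to\Lambda^\times$. For a function $g$, let $\cL(g)$ be
the associated Artin--Schreier sheaf. The sheaf $\cL(g/w)$ is always extended
by zero along $w=0$. The letter $\chi$ denotes the Euler characteristic of a
stalk.

All valuation rings are assumed to have algebraically closed fraction field.
Let $U\to B$ be a separated morphism of schemes of finite type over a field
extension of $k$, and let $\cH$ be a constructible complex on $U$. Let
$\Spec\cO\to B$ be a morphism from a valuation ring with fraction field
$\Omega$, and let $j\colon U_\Omega\to U_\cO$ be the generic fibre. We write
$\Psi_\cO\cH$ for the restriction of $Rj_*(\cH|_{U_\Omega})$ to the closed
fibre.

By \cite[Theorem 1.7]{HS}, the complex $Rj_*(\cH|_{U_\Omega})$ is the unique
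extension of $\cH|_{U_\Omega}$ that is constructible and ULA over $\cO$. Its
formation commutes with extension of valuation rings and with external
products. By uniqueness, $\Psi_\cO\cH$ is the restriction of $\cH$ if $\cH$
is ULA over $B$. For the same reason,
\begin{equation}
\Psi_\cO\cH=\Psi_{\cO/\mathfrak p}\Psi_{\cO_{\mathfrak p}}\cH
\label{eqtrans}
\end{equation}
for every prime ideal $\mathfrak p$. If $\cH|_{U_\Omega}$ has finite support,
then
\begin{equation}
\chi(\Psi_\cO\cH)_x=\sum_{x'\to x}\chi(\cH_{x'}).
\label{eqfin}
\end{equation}
The sum runs over the $x'\in U(\Omega)$ that extend to an $\cO$-point through
$x$. If $B$ is a smooth curve and $\cO$ extends its local ring at a point
$z=0$, then $\Psi_\cO$ is the usual nearby cycles functor, written $\Psi_z$.

Let $B$ be normal and integral over an algebraically closed field $K$. We say
that $\cH$ is {\em good} over $B$ if, for all $b\in B(K)$ and $x\in U_b(K)$,
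the number $\chi(\Psi_\cO\cH)_x$ is the same for all valuation rings
$\cO\supset\cO_{B,b}$ dominating $\cO_{B,b}$.

\begin{lm}\label{lmgood}
{\rm 1.} There is a modification $B'\to B$ such that the pull-back of $\cH$ is
good over every normal modification of $B'$.

{\rm 2.} If $\cH$ is ULA outside a closed subset of $U$ quasi-finite over $B$,
then $\cH$ is good over $B$.
\end{lm}

\begin{proof}
Orgogozo proved that the nearby cycles of $\cH$ over a general base commute
with every base change after a modification of $B$, and without modification
under the hypothesis of 2
(\cite[Th\'eor\`eme 2.1, Proposition 6.1]{Or}; see also \cite[Section 1]{Il}).
When they do, $(\Psi_\cO\cH)_x$ is
$R\Gamma(U_{(x)}\times_{B_{(b)}}\bar\eta,\cH)$ for a geometric generic point
$\bar\eta$ of the strict localization $B_{(b)}$. This does not depend on
$\cO$, because $B_{(b)}$ is irreducible.
\end{proof}

Intersection numbers obey a rule parallel to (\ref{eqfin}). Let $V$ be smooth
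and connected over $K$, and let $U\to V$ be smooth of relative dimension $n$.
Let $\omega$ be a section of $T^*(U/V)$. Let $\cA$ be a cycle of codimension
$n$ on $T^*(U/V)$ whose support has fibres of dimension at most $n$ over $V$.
Let $v\in V(K)$, and let $x\in U_v(K)$ be isolated in, or outside,
$\omega^{-1}|\cA|\cap U_v$. If $\cO$ dominates $\cO_{V,v}$, conservation of
number \cite[10.2]{Fu} gives
\begin{equation}
(\cA_v,\omega_v)_x=\sum_{x'\to x}(\cA_\Omega,\omega_\Omega)_{x'}.
\label{eqcons}
\end{equation}
Indeed, both sides are the degree of the cycle $\omega^*\cA$ on $U_{(x)}$,
which is finite over $V_{(v)}$.

\begin{lm}\label{lmLa}
Let $K$ be an algebraically closed extension of $k$.

{\rm 1.} Let $T=\Spec K[z]$ and $b\geqq1$. Let $U$ be of finite type over $T$,
let $g$ be a function on $U$, and let $x\in U(K)$ lie over $z=0$. If
$(g,z)\colon U\to\bA^1\times T$ is ULA relatively to $\G$ near $x$, then
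$\Psi_z(\G\otimes\cL(g/z^b))_x=0$.

{\rm 2.} Let $\F$ be a constructible complex and $g$ a function on a smooth
affine scheme over $K$. Then $\Psi_w(\F\otimes\cL(g/w))$ is supported on
$(dg)^{-1}SS\F$. At an isolated point $x$ of this set,
\[
\chi\Psi_w(\F\otimes\cL(g/w))_x=(CC\F,dg)_x.
\]
\end{lm}

\begin{proof}
1. Adding a constant to $g$, we may assume $g(x)=0$. Let $N$ be the strict
localization of $\Spec K[u,z]$ at the origin, and let $\mathcal M$ be the
derived direct image of $\G$ by $U_{(x)}\to N$. The sheaf $\cL(u/z^b)$ is
locally constant on the geometric generic fibre $N_{\bar\eta}$ of $N$ over $T$.
Hence, without any hypothesis on $\G$, the projection formula gives
\begin{equation}
\Psi_z(\G\otimes\cL(g/z^b))_x
=R\Gamma(N_{\bar\eta},\mathcal M\otimes\cL(u/z^b)).
\label{eqloc}
\end{equation}
Under the hypothesis, $\mathcal M$ is constant. The right hand side then
vanishes, because $\cL(u/w)$ is ULA over the $w$-line
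\cite[Th\'eor\`eme 2.4.4]{KL}.

2. The assertion on the support follows from 1 and (a). We apply (\ref{eqloc})
with $b=1$ and $z=w$. Nearby cycles over a curve commute with every base
change. So $\mathcal M$ is the pull-back of the complex $\mathcal M_0$ on the
strict localization of the $u$-line whose closed stalk is $\F_x$ and whose
generic stalk is the complex of nearby cycles of $(\F,g)$ at $x$.

We claim that the Euler characteristic of (\ref{eqloc}) is the dimension of
the closed stalk of $\mathcal M_0$ minus the total dimension of its generic
stalk. Both are additive in $\mathcal M_0$. The claim is clear for a sheaf
supported at the origin. For a sheaf with zero closed stalk, it is Laumon's
theorem that the local Fourier transform from $0$ to $\infty$ lies in degree
$1$ and has rank equal to the total dimension \cite[2.4.2, 2.4.3]{La}. (The
case of finite coefficients follows from the $\ell$-adic one by Brauer
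lifting.) Thus the Euler characteristic is $-\dimtot\phi_x(\F,g)$, and we
conclude by (b).
\end{proof}

\subsection{Artin--Schreier twists and non-conical cycles}\label{ssAS}

In this subsection, $k$ is algebraically closed. We begin with two elementary
lemmas which supply test functions.

\begin{lm}\label{lmgen}
Let $U$ be a smooth scheme over $k$ with \'etale coordinates $y_1,\dots,y_n$.
Let $K$ be an algebraically closed field containing elements $c_{ij},v_i$
algebraically independent over $k$, and put
\begin{equation}
g=\sum_{i,j}c_{ij}y_iy_j^p+\sum_iv_iy_i.
\label{eqg}
\end{equation}
Let $A\subset T^*U$ be an irreducible closed subset. If $\dim A<n$, the section
$dg$ does not meet $A_K$. If $\dim A=n$, it meets $A_K$ in a finite non-empty
set lying over the generic point of $A$. In particular, the map
$Z_n(T^*U)\to Z_0(U_K)$, $A\mapsto(A,dg)$, is injective.
\end{lm}

\begin{proof}
Let $\eta_i$ be the fibre coordinates on $T^*U$. The intersection is the fibre
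over $v$ of the morphism $\eta-cy^p\colon A_{k(c)}\to\bA^n_{k(c)}$. This
morphism is the composite of the quasi-finite morphism
$(y^p,\eta)\colon A\to\bA^{2n}$ with a generic linear projection to $\bA^n$.
It is therefore quasi-finite if $\dim A\leqq n$. Finally, $v$ is the generic
point of $\bA^n_{k(c)}$.
\end{proof}

\begin{lm}\label{lmlin}
Let $V$ be a $k$-vector space of dimension $n$ and let
$T\subset V\oplus V^\vee$ be a subspace of dimension $n$. Consider the
following condition on $(V,T)$: the graph of the polar form $V\to V^\vee$ of
some quadratic form on $V$ meets $T$ only in $0$. If $p\ne2$, it holds for
$(V,T)$. If $p=2$, it holds for $(V,T)$ or for $(V\oplus k,T\oplus k)$.
\end{lm}

\begin{proof}
Call a subspace of $V\oplus V^\vee$ isotropic if the standard symplectic form
vanishes on it and, when $p=2$, so does the quadratic form
$(v,\xi)\mapsto\xi(v)$. The maximal isotropic subspaces form one irreducible
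family if $p\neq2$. If $p=2$ and $n\geqq1$, they form two, and $L$ is in the
family of $V$ if and only if $\dim L\cap V\equiv n\bmod 2$. In both cases, the
graphs of polar forms are open and dense in the family of $V$.

We construct a maximal isotropic $L$ with $L\cap T=0$. Suppose that $L$ is
isotropic of dimension $i<n$ and that $L\cap T=L\cap T^\perp=0$. The spaces
$L^\perp\cap T$ and $L^\perp\cap T^\perp$ are non-zero, so they are not
contained in $L$. Taking orthogonals, we see that $L+T^\perp$ and $L+T$ cut
out proper subspaces of $L^\perp/L$. The isotropic vectors span $L^\perp/L$,
and they form an irreducible variety if $i<n-1$. So we can enlarge $L$ by one
dimension, keeping both conditions if $i<n-1$ and keeping $L\cap T=0$ if
$i=n-1$.

If the resulting $L$ is in the family of $V$, the condition holds for $(V,T)$.
Otherwise $p=2$. Then $L\oplus k^\vee$ is in the family of $V\oplus k$ by the
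parity criterion, and it meets $T\oplus k$ only in $0$.
\end{proof}

Let $X$ be an affine scheme, smooth of relative dimension $n$ over
$S=\Spec k[s]$. Let $i\colon X_0\to X$ be the fibre at $s=0$. Let $\G$ be a
constructible complex on $X$ such that $X\to S$ is $SS\G$-transversal. In
particular, $\G$ is ULA over $S$.

A {\em test} is a function $g$ on an affine scheme $U$ \'etale over $X_K$,
where $K$ is an algebraically closed extension of $k$. We write
$dg\colon U_0\to T^*X_0$ for the differential of $g|_{U_0}$. Fix a pair
$r=(a,b)$ of positive integers. Making the base change $s=z^a$, we put
\[
\Psi^r(g)=\Psi_z(\G\otimes\cL(g/z^b)).
\]
This is a constructible complex on $U_0$.

\begin{pr}\label{prA}
There exist a closed subset $\Sigma\subset T^*X_0$ of dimension at most $n$ and
a cycle $A_r\in Z_n(\Sigma)$, with integer coefficients, satisfying the
following condition. For every test $g$, the complex $\Psi^r(g)$ is supported
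on $(dg)^{-1}\Sigma$, and
\begin{equation}
\chi\Psi^r(g)_x=(A_r,dg)_x
\label{eqA}
\end{equation}
at every isolated point $x$ of $(dg)^{-1}\Sigma$. The cycle $A_r$ is uniquely
determined, independently of $\Sigma$, and it is supported on $i^\circ SS\G$.
\end{pr}

\begin{proof}
{\em Step $1$. The set $\Sigma$.}
Let $T=\Spec k[z]$, and consider $\G'=\G\boxtimes\cL(u/z^b)$ on
$X_T\times\bA^1$. It is locally acyclic over $T$. This is clear where $z\ne0$,
and at $z=0$ it follows from the K\"unneth formula and Lemma \ref{lmLa}.1.
By \cite[Corollary 1.5.7]{S3}, a complex locally acyclic over a smooth curve
becomes transversal after a finite faithfully flat base change of smooth
curves. So there is such a morphism $T'\to T$ for which
$X_{T'}\times\bA^1\to T'$ is $C'$-transversal, where $C'$ is the singular
support of the pull-back of $\G'$. Choose $o\in T'$ over $z=0$, and shrink
$T'$ to a connected neighbourhood in which $o$ is the only such point.

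We have $\dim C'\leqq n+2$. By transversality, the part of $C'$ over $o$ has a
closed conical image $\bar C'\subset T^*X_0\times T^*\bA^1$, of dimension at
most $n+2$. Hence the set of $(\omega,u)$ with $(-\omega,(u,du))\in\bar C'$
has dimension at most $n+1$. Choose $c\in k$ such that its fibre
\[
\Sigma=\{\omega\in T^*X_0\mid(-\omega,(c,du))\in\bar C'\}
\]
has dimension at most $n$.

Let $V$ be smooth and connected over $K$, let $U$ be affine and \'etale over
$X_K\times_KV$, and let $g$ be a function on $U$. We regard $g$ as a family of
tests $g_v$. Let $\widetilde\Sigma\subset U_0$ be the inverse image of $\Sigma$
by the differential of $g|_{U_0}$ relative to $V$. We claim that
$\cH=\G\otimes\cL(g/z^b)$ on $U_{T'}$ is ULA over $V\times T'$ outside
$\widetilde\Sigma$.

This is clear away from $o$. Let $x$ be a closed point over $o$, outside
$\widetilde\Sigma$. The complex $\cH$ vanishes over $o$, so adding a constant
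to $g$ does not affect local acyclicity. We may thus assume $g(x)=c$. Now
$\cH$ is the pull-back of $\G'$ by the first morphism of the pair
\[
X_{T'}\times\bA^1\xleftarrow{(\mathrm{pr},g)}U_{T'}\longrightarrow V\times T'.
\]
Suppose that a covector $(\xi,\nu\,du)\in C'$ pulls back at $x$ to a covector
coming from $V\times T'$. Then $\xi|_{X_0}+\nu\,dg_v(x)=0$, where $v$ is the
image of $x$. Since $dg_v(x)\notin\Sigma$, we get $\nu=0$, and so
$\xi|_{X_0}=0$. Transversality over $T'$ then gives $\xi=0$. Since
$U_{T'}\to V\times T'$ is smooth, the pair is $C'$-transversal at $x$, and the
claim follows from (a). Taking $V=\Spec K$, we obtain the assertion on the
support of $\Psi^r(g)$.

\smallskip
{\em Step $2$. Continuity.}
Keep this notation. Let $v\in V(K)$, and let $x$ be isolated in
$(dg_v)^{-1}\Sigma$. Let $\cO$ be a valuation ring of an algebraic closure
$\Omega$ of $K(V)$ dominating $\cO_{V,v}$. We show that
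\begin{equation}
\chi\Psi^r(g_v)_x=\sum_{x'\to x}\chi\Psi^r(g_\Omega)_{x'}.
\label{eqflat}
\end{equation}
Shrinking $U$, we may assume that $\widetilde\Sigma$ is quasi-finite over $V$.
Then $\cH$ is good over $V\times T'$ by Lemma \ref{lmgood}.2. We compare two
composite valuations centred at $(v,o)$.

The first specializes to the generic point of $v\times T'$ and then to $(v,o)$.
Since $\cH$ is ULA away from $o$, it gives the left hand side of
(\ref{eqflat}) by (\ref{eqtrans}). The second specializes to the generic point
of $V\times o$ and then follows $\cO$. It gives the right hand side by
(\ref{eqtrans}) and (\ref{eqfin}).

\smallskip
{\em Step $3$. Rational multiplicities.}
Let $\Sigma_j$ be the irreducible components of $\Sigma$ of dimension $n$. Say
that a pair $(g,x)$ is of type $j$ if $x$ is isolated in $(dg)^{-1}\Sigma$ and
$dg(x)$ lies over the generic point of $\Sigma_j$. Such pairs exist by Lemma
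\ref{lmgen}. We show that the ratio
\[
m_j=\chi\Psi^r(g)_x\big/(\Sigma_j,dg)_x\in\mathbf Q
\]
is the same for all of them.

The ratio is unchanged by extension of $K$ and by \'etale localization. Given
two pairs of type $j$, embed their fields into a common field over
$k(\Sigma_j)$ and take the fibre product of their charts. We may then assume
that they are $(g_0,x)$ and $(g_1,x)$ on the same $U$, with $dg_0(x)=dg_1(x)$.
We may also assume that $U$ has relative \'etale coordinates $y_1,\dots,y_n$.
Consider the family
\[
(1-\lambda)g_0+\lambda g_1+\sum_iv_iy_i,\qquad(\lambda,v)\in\bA^{1+n}.
\]
Solving for $v$ identifies $\widetilde\Sigma$ with
$(U_0\times_{X_0}\Sigma)\times\bA^1$. The point $(x,dg_0(x))$ is a smooth point
of $U_0\times_{X_0}\Sigma$. Hence a single irreducible component of
$\widetilde\Sigma$ passes through $x$ at $(\lambda,v)=(0,0)$ and at $(1,0)$, and
it is the same component at both. The points $x'$ in (\ref{eqflat}) at these
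two parameters all lie over its generic point. So they are conjugate over
$K(\lambda,v)$ and have the same ratio. By (\ref{eqflat}) and (\ref{eqcons}),
this is also the ratio of $(g_0,x)$ and of $(g_1,x)$.

Put $A_r=\sum_jm_j\Sigma_j$. For any test $g$ and any isolated point $x$ of
$(dg)^{-1}\Sigma$, use the family $g+\sum_iv_iy_i$. Now
$\widetilde\Sigma=U_0\times_{X_0}\Sigma$, so each pair $(g_\Omega,x')$ in
(\ref{eqflat}) is of some type $j$. Thus (\ref{eqA}) follows from
(\ref{eqflat}) and (\ref{eqcons}).

\smallskip
{\em Step $4$. Integrality.}
Take a $k$-point $\omega$ of $\Sigma_j$ at which $\Sigma$ is smooth, lying over
$x\in X_0$. In \'etale coordinates centred at $x$, apply Lemma \ref{lmlin} to
$T_\omega\Sigma_j\subset T_xX_0\oplus T_x^*X_0$. If its condition holds, there
is a polynomial $g$ of degree at most $2$ such that $dg$ meets $\Sigma_j$
transversally at $\omega$. Then $m_j=\chi\Psi^r(g)_x$ is an integer.

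Otherwise $p=2$, and we apply Steps 1--3 to the pull-back of $\G$ to
$X\times\Spec k[t]$. With the same $T'$ and $c$, the set $\Sigma$ is replaced by
its product with the zero section of $T^*\bA^1$. The multiplicity $m'_j$ of the
component corresponding to $\Sigma_j$ is an integer, by Lemma \ref{lmlin} and
the previous case. Let $(g,x)$ be of type $j$, and use the test $g+t^3$ at
$(x,0)$. The intersection number is $2(\Sigma_j,dg)_x$. By the K\"unneth formula
and Lemma \ref{lmLa}.2 for the function $t^3$, the Euler characteristic is
$-2\chi\Psi^r(g)_x$. Hence $m_j=-m'_j$ is an integer.

\smallskip
Uniqueness follows from Lemma \ref{lmgen}. Finally, suppose that
$dg(x)\notin i^\circ SS\G$. Then $(g,s)\colon U\to\bA^1\times S$ is
$SS\G$-transversal at $x$, so $\Psi^r(g)_x=0$ by (a) and Lemma \ref{lmLa}.1.
Therefore $m_j=0$ unless $\Sigma_j\subset i^\circ SS\G$.
\end{proof}

\subsection{Pull-back by transversal morphisms}\label{sspb}

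We return to a perfect field $k$ of characteristic $p>0$.

\begin{pr}\label{prfib}
Let $X\to S=\Spec k[s]$ be a smooth morphism of smooth spaces of relative
dimension $n$, and let $i\colon X_0\to X$ be the fibre at $0$. Let $\G$ be a
constructible complex such that $X\to S$ is $SS\G$-transversal along $X_0$.
Then
\[
CCi^*\G=i^!CC\G\qquad\text{in }\CH_n(i^\circ SS\G).
\]
\end{pr}

\begin{proof}
Shrinking $X$, we may assume transversality everywhere. Put $Z=i^\circ SS\G$.
By uniqueness, the cycles $A_r$ of Proposition \ref{prA} on the affine \'etale
charts of $X_{\bar k}$ glue and are Galois invariant. Since $k$ is perfect,
they descend to a cycle $A_r\in Z_n(Z)$.

Let $\cA_r$ be the closure in $Z\times\bP^1$ of the image of
$A_r\times\mathbf G_m$ by $(\omega,\tau)\mapsto(\tau^{-1}\omega,\tau)$. Its fibres
$A_r^0$ and $A_r^\infty$ at $\tau=0$ and $\tau=\infty$ are rationally equivalent
in $Z$.

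Push $-CC\G$ forward to $T^*(X/S)$ and discard the components lying over closed
points of $S$. Call the result $\cA$. Its fibre $\cA_0$ represents $i^!CC\G$ by
Lemma \ref{lmform}.4. Its geometric generic fibre is the characteristic cycle of
the restriction of $\G$. This follows from (d) over $\overline{k(s)}$, since the
immersion of the generic fibre is properly transversal.

It suffices to find pairs $r_1,\dots,r_N$ such that
\begin{equation}
CCi^*\G=A^0_{r_1},\qquad
A^\infty_{r_\nu}=A^0_{r_{\nu+1}}\quad(1\leqq\nu<N),\qquad
A^\infty_{r_N}=\cA_0.
\label{eqchain}
\end{equation}
These are equalities of cycles, so we may assume $k$ algebraically closed.
Cover $X_0$ by finitely many affine \'etale charts $U\to X$ with relative
\'etale coordinates. On each of them, let $g$ be the function (\ref{eqg}) over
a field $K$ as in Lemma \ref{lmgen}. Let $B=\Spec K[s,w]$, and consider
$\cH=\G\otimes\cL(g/w)$ on $U\times_SB$.

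Every modification of $B$ is dominated by a succession of blow-ups at closed
points. So, by Lemma \ref{lmgood}.1, there is such a succession $B'\to B$,
starting at the origin, over which $\cH$ is good for all the charts $U$. The
strict transform $E_0$ of $s=0$ is joined to the strict transform $E_{N+1}$ of
$w=0$ by a chain of exceptional curves $E_1,\dots,E_N$. The chain changes only
when one of its nodes is blown up. By induction, $E_\nu$ is the monomial divisor
on which $s$ and $w$ have orders $a_\nu$ and $b_\nu$, for coprime positive
integers with $b_\nu/a_\nu$ increasing. The function $s^{b_\nu}/w^{a_\nu}$ is a
coordinate on $E_\nu$, with a zero at $E_{\nu-1}\cap E_\nu$ and a pole at
$E_\nu\cap E_{\nu+1}$. Put $r_\nu=(a_\nu,b_\nu)$.

Let $x\in U_0(K)$. We compute $\chi(\Psi_\cO\cH)_x$ by (\ref{eqtrans}), for
composite valuations that specialize first to the generic point of some $E_\nu$
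and then to a node of the chain.

For $E_0$, the first step gives $i^*\G\otimes\cL(g/w)$, because $\G$ is ULA over
$S$. The second step gives $(CCi^*\G,dg)_x$ by Lemmas \ref{lmLa}.2 and
\ref{lmgen}.

For $1\leqq\nu\leqq N$, substitute $s=z^{a_\nu}$ and $w=z^{b_\nu}/\tau$. The
$z$-adic valuation of $K(\tau,z)$ is centred at the generic point of $E_\nu$,
and the coordinate on $E_\nu$ becomes $\tau^{a_\nu}$. So the first step gives
$\Psi^{r_\nu}(\tau g)$ over $\overline{K(\tau)}$. Lemma \ref{lmgen} applies to
$\tau g$, so this complex has finite support. By (\ref{eqA}), its Euler
characteristics form the $0$-cycle
$(A_{r_\nu},\tau\,dg)=(\tau^{-1}A_{r_\nu},dg)$. By (\ref{eqfin}) and
(\ref{eqcons}), the second step gives $(A^0_{r_\nu},dg)_x$ at
$E_{\nu-1}\cap E_\nu$ and $(A^\infty_{r_\nu},dg)_x$ at $E_\nu\cap E_{\nu+1}$.
Here (\ref{eqcons}) applies because the fibres of $|\cA_{r_\nu}|$ at $0$ and
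$\infty$ are defined over $k$ and of dimension at most $n$, so they meet $dg$ in
finite sets.

For $E_{N+1}$, note that the coefficients of $g$ remain algebraically
independent over $\overline{k(s)}$. By Lemmas \ref{lmLa}.2 and \ref{lmgen}, the
first step gives a complex with finite support over $\overline{K(s)}$. Its Euler
characteristics form the intersection of $dg$ with the generic fibre of $\cA$.
As before, the second step gives $(\cA_0,dg)_x$.

Since $\cH$ is good over $B'$, the two values obtained at each node agree. Thus
the two sides of each equality in (\ref{eqchain}) have the same intersection
with $dg$ on every chart. They are equal by Lemma \ref{lmgen}.
\end{proof}

For example, let $p>2$ and $\G=\cL(y/s^p)$ on $\Spec k[y,s]$. Then $CCi^*\G=0$,
while $\cA_0$ is minus the zero section. The cycle $A_{(1,p)}$ is minus the
graph of $-dy$, and scaling it gives the rational equivalence between the two.

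The next theorem is not needed in Section \ref{sdir}. It removes the word
``properly'' from the formula in (d).

\begin{thm}\label{thmpb}
Let $h\colon W\to X$ be an $SS\F$-transversal morphism of smooth spaces over a
perfect field of characteristic $p>0$. Then
\[
CCh^*\F=h^!CC\F\qquad\text{in }\CH_{\dim W}(h^\circ SS\F).
\]
\end{thm}

\begin{proof}
The graph of $h$ is closed in an open subspace of $W\times X$. By (d), we may
therefore assume that $h$ is a closed immersion. Let $\widetilde X\to\bA^1$ be
the deformation to the normal bundle $q\colon N\to W$. Let
$i\colon N\to\widetilde X$ be its fibre at $0$, and let
$\rho\colon\widetilde X\to X$ be the projection. The morphism $\rho i=hq$ is
$SS\F$-transversal, and $\widetilde X\smallsetminus N=X\times\mathbf G_m$. Hence
the pair $X\gets\widetilde X\to\bA^1$ is $SS\F$-transversal.

The class $CC\rho^*\F-\rho^!CC\F$ vanishes outside $N$, so it is killed by $i^!$.
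Proposition \ref{prfib} now gives
\[
q^!CCh^*\F=CCi^*\rho^*\F=i^!\rho^!CC\F=q^!h^!CC\F.
\]
We conclude by Lemma \ref{lmform}.3.
\end{proof}

\section{Frobenius twists and the direct image}\label{sdir}

\subsection{Direct image by a relative Frobenius}\label{ssFr}

\begin{pr}\label{prFr}
Let $\phi\colon X\to X'$ be a finite faithfully flat morphism of smooth spaces
such that $\cO_{X'}\subset\phi_*\cO_X$ contains all $p$-th powers. Then
$\delta(\phi,\F)=0$ for every constructible complex $\F$ on $X$.
\end{pr}

\begin{proof}
Let $E=\Spec\operatorname{Sym}(\phi_*\cO_X)$. It is a vector bundle over $X'$,
say of rank $N$, and there is a canonical closed immersion $\iota\colon X\to E$.
Let $\mathrm{Fr}\colon E\to E'$ be the relative Frobenius over $X'$, whose target
is again a vector bundle. By the hypothesis on $p$-th powers, we have
$\mathrm{Fr}\circ\iota=a\circ\phi$ for a section $a\colon X'\to E'$. Put
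$\mathcal K=\iota_*\F$. By (\ref{eqcomp}),
\[
\delta(\mathrm{Fr},\mathcal K)=a_!\delta(\phi,\F).
\]
By Lemma \ref{lmform}.3, it suffices to show that the left hand side vanishes.

Put $C=SS\mathcal K=\iota_\circ SS\F$. The section $1$ of $\phi_*\cO_X$ defines a
linear function on $E$ that equals $1$ on $X$. Each irreducible component of $C$
is stable under adding multiples of its differential. Consequently
\begin{equation}
\text{no irreducible component of $C$ lies in }E\times_{X'}T^*X'.
\label{eqnot}
\end{equation}

Let $H=\mathrm{Hom}(E,E')$, a vector bundle over $X'$. Put
$P=E\times_{X'}H\times\bA^1$ and $P'=E'\times_{X'}H\times\bA^1$, and define
\[
\Phi\colon P\to P',\qquad
\Phi(x,\alpha,s)=(\mathrm{Fr}(x)+s\alpha x,\ \alpha,\ s).
\]
This morphism is finite and flat, and it is \'etale where $s\det\alpha\neq0$.
Let $\mathcal K_P$ be the pull-back of $\mathcal K$ to $P$, and let
$D=\Phi_\circ SS\mathcal K_P$.

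Trivialize $E$ locally. Write a covector on $P'$ as $(\xi',\beta,\sigma,\eta)$,
where the components refer to the fibres of $E'$, the fibres of $H$, the line
$\bA^1$ and the base $X'$. Its pull-back at $(x,\alpha,s)$ is
\[
\bigl(s\,{}^t\!\alpha\xi',\ \ \beta+s\,\xi'\,{}^t\!x,\ \
\sigma+\langle\xi',\alpha x\rangle,\ \ \eta\bigr).
\]
So $D$ is the image of the set of quadruples $(c,\alpha,s,\xi')$ with
\[
c\in C,\qquad s\,{}^t\!\alpha\xi'=\xi(c),
\]
where $\xi(c)$ is the component of $c$ along the fibres of $E$. The components
$\beta$ and $\sigma$ are determined by these data, and
$\sigma=-\langle\xi',\alpha x\rangle$. In particular, $P'\to\bA^1$ is
$D$-transversal.

We claim that the part of $D$ over $s\neq0$, $\det\alpha=0$ has dimension less
than $\dim P'=\dim E+N^2+1$. Fix $s\neq0$ and $c$. If $\xi(c)\ne0$, the pairs
$(\alpha,\xi')$ form an affine bundle over $\{\xi'\ne0\}$. This is irreducible of
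dimension $N^2$, and $\det\alpha$ does not vanish identically on it. If
$\xi(c)=0$, the pairs form a set of dimension $N^2$. But such $c$ form a set of
dimension less than $\dim E$, by (\ref{eqnot}). This proves the claim.

The class $\delta(\Phi,\mathcal K_P)\in\CH_{\dim P'}(D)$ vanishes over the open
set $s\det\alpha\ne0$, where $\Phi$ is finite \'etale. By the claim and the
localization sequence, it vanishes over $s\neq0$. Let $i\colon P'_0\to P'$ be the
fibre at $s=0$. By Lemma \ref{lmform}.4,
\[
i^!CC\Phi_*\mathcal K_P=i^!\Phi_!CC\mathcal K_P.
\]
The left hand side is $CC\Phi_{0*}\mathcal K_{P_0}$ by Proposition \ref{prfib}.
The right hand side is $\Phi_{0!}CC\mathcal K_{P_0}$ by Lemma \ref{lmform}.2 and
(d). The equality holds in the Chow group of
$i^\circ D=\Phi_{0\circ}SS\mathcal K_{P_0}$. Hence
$\delta(\Phi_0,\mathcal K_{P_0})=0$.

Finally, $\Phi_0$ is the base change of $\mathrm{Fr}$ by the vector bundle
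$q\colon P'_0\to E'$. So $q^!\delta(\mathrm{Fr},\mathcal K)=0$, and we conclude
by Lemma \ref{lmform}.3.
\end{proof}

Let $f\colon X\to Y$ be a smooth morphism of smooth spaces. For $e\geqq0$, let
$f^{(e)}\colon X^{(e)}\to Y$ be its base change by the $e$-th power of the
absolute Frobenius of $Y$. We regard $X^{(e)}$ as a smooth space over $k$ through
$f^{(e)}$. Let $\F^{(e)}$ be the pull-back of $\F$ to $X^{(e)}$.

The relative Frobenius $\phi\colon X^{(e)}\to X^{(e+1)}$ is a universal
homeomorphism over $Y$ and satisfies the hypothesis of Proposition \ref{prFr}.
Pull-back by an absolute Frobenius is isomorphic to the identity, so
$\phi_*\F^{(e)}=\F^{(e+1)}$. By (c), the sets $f^{(e)}_\circ SS\F^{(e)}$ decrease
with $e$. Also $Rf^{(e)}_*\F^{(e)}=Rf_*\F$. Proposition \ref{prFr} and
(\ref{eqcomp}) give the following.

\begin{cor}\label{corFr}
If $f$ is smooth and is proper on the support of $\F$, then
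$\delta(f^{(e)},\F^{(e)})$ is the image of $\delta(f^{(e+1)},\F^{(e+1)})$ for
every $e\geqq0$.\qed
\end{cor}

\subsection{Dimension of the direct image of the singular support}\label{ssdim}

\begin{thm}\label{thmdim}
Let $f\colon X\to Y$ be a smooth morphism of smooth spaces over a perfect field
of characteristic $p>0$, and let $m=\dim Y$. For every constructible complex $\F$
on $X$ and all sufficiently large $e$,
\begin{equation}
\dim f^{(e)}_\circ SS\F^{(e)}\leqq m.
\label{eqdim}
\end{equation}
\end{thm}

\begin{proof}
It suffices to find one such $e$, and we may assume $k$ algebraically closed. The
question is \'etale local on $X$ and $Y$, so we may assume both affine. Embed $X$
as a closed subscheme of $\bA^N\times Y$. By (c), this does not change the sets in
(\ref{eqdim}). After extension by zero, we may thus assume $X=M\times Y$ with
$M=\bP^N$.

For any smooth scheme $Y'$ and any complex $\G$ on $M\times Y'$, put
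\[
Z(\G)=\mathrm{pr}_{2\circ}SS\G\subset T^*Y'.
\]
This is the closed conical set of those $\eta$ such that $(0,\eta)\in SS\G$ at
some point of $M$. The twist relative to $Y'$ is
$\G^{(e)}=(\varphi^e\times1)_*\G$, where $\varphi\colon M\to M$ raises the
coordinates to the $p$-th power. Hence twisting commutes with pull-back, proper
direct image and extension by zero in the variable $Y'$.

A closed immersion $Y\to\bA^r$ increases both sides of (\ref{eqdim}) by $r-m$,
by (c). Extending by zero once more, we may assume $Y=\bP^m$ with $m\geqq1$.

Let $v\colon Y\to\bP=\bP^L$ be the Veronese embedding of a degree $d\geqq2$ prime
to $p$, and put $\G=(1\times v)_*\F$. Let
$\bP\xleftarrow{q}Q\xrightarrow{q^\vee}\bP^\vee$ be the universal hyperplane.
Define the Radon transforms in the second variable by
\[
\mathcal R=R(1\times q^\vee)_*(1\times q)^*,\qquad
\mathcal R^\vee=R(1\times q)_*(1\times q^\vee)^*.
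\]
By \cite[Corollary 1.5.3]{S3}, any morphism of schemes of finite type over $k$
becomes transversal to the singular support of a given complex after passing to a
dense open subset of the target and pulling back by a power of its Frobenius.
Apply this to $M\times\bP^\vee\to\bP^\vee$ and $\mathcal R\G$. Since
$(\mathcal R\G)^{(e)}=\mathcal R(\G^{(e)})$, we obtain an integer $e$ and a dense
open subset $V\subset\bP^\vee$ such that
\begin{equation}
Z(\mathcal R(\G^{(e)}))\text{ lies in the zero section over }V.
\label{eqV}
\end{equation}

The morphism $Q\times_{\bP^\vee}Q\to\bP\times\bP$ has fibres $\bP^{L-2}$ off the
diagonal and $\bP^{L-1}$ on it. The powers of the hyperplane class of $\bP^\vee$
therefore give the usual inversion triangle
\[
\mathrm{pr}_1^*\mathcal N\longrightarrow
\mathcal R^\vee\mathcal R(\G^{(e)})\longrightarrow
\G^{(e)}(1-L)[2-2L]\longrightarrow,
\]
where $\mathcal N=\bigoplus_{j=0}^{L-2}R\mathrm{pr}_{1*}\G^{(e)}(-j)[-2j]$ is a
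complex on $M$. The set $Z(\mathrm{pr}_1^*\mathcal N)$ lies in the zero section.
By (c) and (d), we get
\[
Z(\G^{(e)})\subset T^*_{\bP}\bP\ \cup\
q_\circ q^{\vee\circ}Z(\mathcal R(\G^{(e)})).
\]
So, for a non-zero $\eta\in Z(\G^{(e)})$ at a point $y$, there are a hyperplane
$H\ni y$ and a covector $\zeta\in Z(\mathcal R(\G^{(e)}))$ at $H$ such that
$(\eta,-\zeta)$ is conormal to $Q$ at $(y,H)$. This forces $\zeta\neq0$, and it
forces $H$ to be the unique hyperplane through $y$ to which $\eta$ is conormal.
By (\ref{eqV}), we have $H\notin V$.

Choose $H\in V$ that cuts out on $Y$ a smooth hypersurface $\{h=0\}$, where $h$ is
a form of degree $d$. We have $Z(\G^{(e)})=v_\circ Z(\F^{(e)})$. By the last
paragraph, $Z(\F^{(e)})$ contains no non-zero covector conormal to $\{h=0\}$.

Since $p\nmid d$ and the hypersurface is smooth, the partial derivatives of $h$
have no common zero. They define a morphism $\gamma\colon Y\to Y^\vee$ to the dual
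projective space. Identify $\bP(T^*Y)$ with the incidence variety in
$Y\times Y^\vee$. By Euler's formula, the graph $\Gamma$ of $\gamma$ meets
$\bP(T^*Y)$ exactly in the projectivized conormal bundle of $\{h=0\}$. Hence
$\Gamma$ is disjoint from the closed subset $\bP(Z(\F^{(e)}))$.

On the other hand, if $h_1,h_2$ are the two hyperplane classes, then
\[
[\Gamma]=\sum_{j=0}^m(d-1)^jh_1^jh_2^{m-j}.
\]
All the coefficients are positive, so $\Gamma$ meets every closed subvariety of
$Y\times Y^\vee$ of dimension at least $m$. Therefore
$\dim\bP(Z(\F^{(e)}))\leqq m-1$, which gives (\ref{eqdim}).
\end{proof}

\subsection{Characteristic cycle of a proper direct image}\label{ssmain}

Let $k$ be any perfect field. In characteristic $0$, we put $X^{(e)}=X$ and
$\F^{(e)}=\F$. Then Corollary \ref{corFr} is trivial. The inequality
(\ref{eqdim}) also holds, because $f_\circ SS\F$ is isotropic
\cite[Lemma 2.2.6, Proposition 2.2.7.1]{S3}. We use the following theorem of Saito.

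\begin{thm}[{\cite[Theorem 2.2.5]{S3}}]\label{thmS}
Let $f\colon X\to Y$ be a quasi-projective morphism of smooth schemes over $k$,
proper on the support of $\F$. If $Y$ is projective and
$\dim f_\circ SS\F\leqq\dim Y$, then $\delta(f,\F)=0$.
\end{thm}

\begin{thm}\label{thmmain}
Let $f\colon X\to Y$ be a morphism of smooth spaces over a perfect field $k$, and
let $m=\dim Y$. Let $\F$ be a constructible complex of $\Lambda$-modules on $X$
such that $f$ is proper on its support.

{\rm 1.} We have
\begin{equation}
CCRf_*\F=f_!CC\F\qquad\text{in }\CH_m(f_\circ SS\F).
\label{eqmain}
\end{equation}

{\rm 2.} Assume that $f$ is smooth. For all sufficiently large $e$, the inequality
{\rm(\ref{eqdim})} holds, and
\begin{equation}
CCRf_*\F=f^{(e)}_!CC\F^{(e)}
\label{eqcycle}
\end{equation}
as cycles on $T^*Y$.
\end{thm}

\begin{proof}
The graph of $f$ is closed in an open subspace of $X\times Y$, which is smooth over
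$Y$. By (c) and (\ref{eqcomp}), we may assume that $f$ is smooth.

By Theorem \ref{thmdim}, the class $\delta(f^{(e)},\F^{(e)})$ is a cycle on $T^*Y$
for large $e$. By Corollary \ref{corFr}, this cycle is independent of such $e$ and
represents $\delta(f,\F)$. Denote it by $\varepsilon(f,\F)$. It is additive in
$\F$, and it commutes with \'etale base change on $Y$. Both assertions follow if
we show $\varepsilon(f,\F)=0$. For this we may assume that $Y$ is affine.

\smallskip
First, let $f$ be the projection $\bP^N\times Y\to Y$. Choose a closed immersion
$\iota\colon Y\to\bA^r$. Let $\bar\F$ be the extension of $\F$ by zero to
$\bP^N\times\bP^r$, and let $\bar f$ be the projection to $\bP^r$. Theorem
\ref{thmS}, applied to $\bar\F^{(e)}$ for large $e$, gives
$\varepsilon(\bar f,\bar\F)=0$. By (c) and (\ref{eqcomp}), the restriction of this
cycle over $\bA^r$ is $\iota_!\varepsilon(f,\F)$. Since $\iota_!$ is injective on
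cycles, we get $\varepsilon(f,\F)=0$. This proves (\ref{eqmain}) for the projection
$\bP^N\times Y'\to Y'$ over {\em every} smooth space $Y'$.

\smallskip
In general, we use noetherian induction on the support $B$ of $\F$, with its
reduced structure. By Chow's lemma (for algebraic spaces, see
\cite[IV, Theorem 3.1]{Kn}), there is a closed subspace $W\subset\bP^N\times B$
such that $W\to B$ is an isomorphism over a dense open subspace and
$W\to\bP^N\times Y$ is a closed immersion. Let $\G$ be the pull-back of $\F$ to
$W$, regarded as a complex on $\bP^N\times X$. Let
$\pi\colon\bP^N\times X\to X$ be the projection. The cone of $\F\to R\pi_*\G$ has
smaller support than $\F$. So it suffices to show $\varepsilon(f,R\pi_*\G)=0$.

Apply Theorem \ref{thmdim} to $f\pi$ and $\G$. It gives an integer $e$ such that
\[
Z=(f\pi)^{(e)}_\circ SS\G^{(e)}
\]
has dimension at most $m$. Twisting is a base change on $Y$. So $\G^{(e)}$ is a
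complex on $\bP^N\times X^{(e)}$, supported on a closed subspace that embeds as a
closed subspace in $\bP^N\times Y$. Moreover $(R\pi_*\G)^{(e)}=R\pi_{1*}\G^{(e)}$,
where $\pi_1\colon\bP^N\times X^{(e)}\to X^{(e)}$ is the projection. We have
\[
f^{(e)}\circ\pi_1=\pi_2\circ f',
\]
where $f'=1\times f^{(e)}$ and $\pi_2\colon\bP^N\times Y\to Y$ is the projection.
Applying (\ref{eqcomp}) to both composites, we obtain
\[
\delta(f^{(e)},R\pi_{1*}\G^{(e)})+f^{(e)}_!\delta(\pi_1,\G^{(e)})
=\delta(\pi_2,Rf'_*\G^{(e)})+\pi_{2!}\delta(f',\G^{(e)})
\]
in $\CH_m(Z)$. The terms with $\delta(\pi_1,-)$ and $\delta(\pi_2,-)$ vanish by the
first case. The last term vanishes by Lemma \ref{lmimm}. Since $\dim Z\leqq m$, the
group $\CH_m(Z)$ is the group of cycles $Z_m(Z)$, and the first term is the cycle
$\varepsilon(f,R\pi_*\G)$. Hence this cycle is zero.
\end{proof}

When $Y$ is a curve, we obtain a conductor formula that requires neither the
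quasi-projectivity nor the generic transversality assumed in
\cite[Theorem 2.2.3]{S3}. As before, one arranges that $f$ is smooth by passing to
the graph.

\begin{cor}
Let $f\colon X\to Y$ be a smooth morphism of smooth schemes over $k$, with
$\dim Y=1$. Assume that $f$ is proper on the support of $\F$. For all sufficiently
large $e$ and every closed point $y\in Y$, the Artin conductor of the direct image
is given by
\[
-a_yRf_*\F=(CC\F^{(e)},df^{(e)})_{T^*X^{(e)},\,X^{(e)}_y}.
\]
The right hand side is the intersection number, localized along the fibre, with the
differential of a local coordinate at $y$.
\end{cor}

\begin{proof}
Compare the coefficients of $T^*_yY$ in (\ref{eqcycle}). They are the two sides of
the formula, by \cite[Lemma 5.11.3]{S1} and \cite[Lemma 2.1.3]{S3} respectively.
\end{proof}

\end{document}
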